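# The global law implies the local law for orthogonal polynomial ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuer and Duits proved a local law of large numbers for the orthogonal polynomial ensemble of a regular measure, near points where the measure is absolutely continuous with a continuous positive density $w$. We show that for every compactly supported measure the global law implies the local law at almost every point where $w>0$, on every scale $1/n\ll\ell\ll1$. The failure probability is $\exp(-c(n\ell)^2)$, and this speed is optimal. The proof also removes the Szegő condition from the Máté–Nevai–Totik theorem on Christoffel functions. We further prove a scale-free sub-Gaussian inequality for arbitrary measures, and a central limit theorem on all mesoscopic scales at every Lebesgue point of positive density.

## 1. Introduction

Throughout, $\mu=w\,dt+\mu_{\rm sing}$ is a probability measure on $\mathbb R$ with finite moments and infinite support. Its orthogonal polynomial ensemble is the random vector $(\lambda_1,\dots,\lambda_n)$ with law proportional to $\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_j d\mu(\lambda_j)$. With $p_j$ the orthonormal polynomials, put
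$$K_n(\zeta,\xi)=\sum_{j<n}p_j(\zeta)\overline{p_j(\xi)},\qquad d\nu_n=\frac1nK_n(t,t)\,d\mu(t),\qquad X_n(f;x,\ell)=\sum_{j=1}^nf\Big(\frac{\lambda_j-x}{\ell}\Big).$$
Test functions are real. The measure $\nu_n$ is the mean empirical measure.

The *global law* holds if $\nu_n$ has a weak limit $\nu$. This is the hypothesis of the global law of large numbers in [BD1, Theorem 1.1]. It holds for every Stahl–Totik regular measure whose support has positive capacity, and $\nu$ is then the equilibrium measure of the support [S].

We call $x$ a *positive Lebesgue point* if $0<w(x)<\infty$ and the total variation of $\mu-w(x)\,dt$ on $[x-r,x+r]$ is $o(r)$ as $r\to0$. Almost every point of $\{w>0\}$ has this property.

### Previous results

**Local law.** Breuer and Duits [BD1, Theorem 1.3] assume that $\mu$ is regular and that near $x$ it is absolutely continuous with a continuous positive density. For $\ell=n^{-\alpha}$, $0<\alpha<1$, they prove a law of large numbers for $X_n(f;x,\ell)/(n\ell)$ with failure probability $2\exp(-cn\ell)$. Precise local laws are known for varying weights $e^{-nV}$ with smooth $V$; see for example [BMP]. They do not apply to rough measures.

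**Christoffel functions.** The limit $w(x)K_n(x,x)/n\to\nu'(x)$ is known almost everywhere in two settings:

- for regular measures satisfying the local Szegő condition $\log w\in L^1(I)$, by Máté, Nevai and Totik [MNT2, T];
- for ergodic Jacobi matrices, by Avila, Last and Simon [ALS].

For general measures, Last and Simon [LS] proved $K_n(x,x)=O(n\log^{1+\delta}n)$ a.e. on $\{w>0\}$. Eichinger, Lukić and Simanek [ELS] proved sine-kernel universality at every positive Lebesgue point, on the implicit scale $1/K_n(x,x)$. For regular measures, the identification of that scale has continued to rely on the Szegő condition; see the recent accounts in [BN, EKLY].

**Fluctuations.** Breuer and Duits [BD2] bound the mesoscopic variance under boundedness assumptions on the weight and the polynomials. They prove a central limit theorem on scales $n^{-\alpha}$ when the recurrence coefficients converge at a rate $n^{-\beta}$ with $\beta>\alpha$. Further cases are treated in [La, O].

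### New results

**Theorem 1 (local law).** *Let $\mu$ have compact support. There is a set $G$ of positive Lebesgue points with properties (a)–(d) below. It contains almost every point of $\{w>0\}$, and also every positive Lebesgue point at which*
$$\limsup_{r\to0}\frac1r\int_{x-r}^{x+r}\log^+\frac1{w(t)}\,dt<\infty.\tag{1}$$
*For $x\in G$ there are $C,\ell_0>0$ such that:*

**(a)** *$C^{-1}n\le K_n(x,x)\le Cn$ for all $n$.*

**(b)** *$\mathbb P(\text{no }\lambda_j\text{ lies in }[x-\ell,x+\ell])\ge e^{-C(n\ell)^2}$ whenever $1/n\le\ell\le\ell_0$.*

*Suppose also that $\nu_n\to\nu$ weakly, possibly along a subsequence, to which $n$ is then restricted. Then for $x\in G$:*

**(c)** *The derivative $\rho(x)=\lim_{r\to0}\nu([x-r,x+r])/2r$ exists in $(0,\infty)$, and*
$$\frac{w(x)K_n(x,x)}{n}\to\rho(x).$$

**(d)** *Let $\ell_n\to0$ and $n\ell_n\to\infty$. For every compactly supported Riemann integrable $f$ and every $\varepsilon>0$ there is $c>0$ such that, for large $n$,*
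$$\mathbb P\left(\Big|\frac{X_n(f;x,\ell_n)}{n\ell_n}-\rho(x)\int f\,dt\Big|\ge\varepsilon\right)\le2e^{-c(n\ell_n)^2}.$$

Condition (1) holds wherever $w$ is continuous and positive. The proof also shows that both centrings used in [BD1] converge to $\rho(x)\int f$. So Theorem 1 contains [BD1, Theorem 1.3], with the speed squared. The almost-everywhere statement needs no continuity, no Szegő condition and no restriction on $\mu_{\rm sing}$, and the support need not contain an interval.

In particular, the Máté–Nevai–Totik asymptotics hold a.e. on $\{w>0\}$ for *every* regular measure. By [ELS], sine-kernel universality then holds on the scale $1/(n\rho(x))$.

Part (b) shows that the speed in (d) is optimal when $\int f\neq0$ and $\varepsilon<\rho(x)|\int f|$. By the Borel–Cantelli lemmas, the convergence in (d) is almost sure if $n\ell_n/\sqrt{\log n}\to\infty$. It is not almost sure if $n\ell_n=o(\sqrt{\log n})$, $\int f\ne0$, and the ensembles for $n=1,2,\dots$ are independent.

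The next two theorems use the seminorm introduced in [BD2],
$$|f|_*=\sup_{s\ne t}\sqrt{1+s^2}\sqrt{1+t^2}\,\frac{|f(s)-f(t)|}{|s-t|}.$$
It is finite for every compactly supported Lipschitz function.

**Theorem 2 (concentration).** *For every $\mu$, $n$, $x$, $\ell>0$ and $f$ with $0<|f|_*<\infty$, the variable $X=X_n(f;x,\ell)$ satisfies*
$$\operatorname{Var}X\le\tfrac14|f|_*^2,\qquad \mathbb E\,e^{s(X-\mathbb EX)}\le e^{s^2|f|_*^2/8}\quad(s\in\mathbb R).$$
*Consequently $\mathbb P(\pm(X-\mathbb EX)\ge r)\le\exp(-2r^2/|f|_*^2)$ for all $r>0$.*

**Theorem 3 (central limit theorem).** *Let $x$ be a positive Lebesgue point of $\mu$, and let $\ell_n\to0$ with $\ell_nK_n(x,x)\to\infty$. For compactly supported $\mu$, the last condition follows from $n\ell_n\to\infty$. If $|f|_*<\infty$, then*
$$X_n(f;x,\ell_n)-\mathbb EX_n(f;x,\ell_n)\Longrightarrow N(0,\Sigma_f^2),\qquad \Sigma_f^2=\frac1{4\pi^2}\iint\Big(\frac{f(s)-f(t)}{s-t}\Big)^2ds\,dt.$$

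Theorem 3 needs no information on the recurrence coefficients or on the number of components of the support. Both issues were raised in [BD2]. Theorems 1 and 3 concern a fixed measure and say nothing where $w=0$. Theorem 2 also applies to singular and $n$-dependent measures.

### Tools and notation

We use basic potential theory [R], the Hardy–Littlewood maximal operator $M$, and the standard determinantal formulas recalled in [BD1, §2.1]. Only in part (c) of Theorem 1 do we use the following result.

**Theorem ELS** [ELS, Theorem 1.2 and the remark after it]. *Let $\mu$ have compact support, let $x$ be a positive Lebesgue point, and put $\tau_n=w(x)K_n(x,x)$. Then, locally uniformly in $\zeta,\xi\in\mathbb C$,*
$$\frac{K_n(x+\zeta/\tau_n,\,x+\xi/\tau_n)}{K_n(x,x)}\to\frac{\sin\pi(\bar\xi-\zeta)}{\pi(\bar\xi-\zeta)}.$$

Let $\mathcal P_n$ be the space of polynomials of degree less than $n$, with the $L^2$ norm $\|\cdot\|$ of the underlying measure. We have
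$$K_n(\zeta,\zeta)=\max_{0\neq P\in\mathcal P_n}\frac{|P(\zeta)|^2}{\|P\|^2},\qquad K_n(a+iy,a+iy)\ge K_n(a,a)\quad(a,y\in\mathbb R).\tag{2}$$
The inequality holds because the zeros of each $p_j$ are real. For nonreal $\zeta$, the Poisson kernel is
$$\omega_\zeta(t)=\frac{|\operatorname{Im}\zeta|}{\pi|t-\zeta|^2}.$$
A nonzero polynomial satisfies $\log|P(\zeta)|\le\int\omega_\zeta\log|P|\,dt$. Equality holds if $P$ has no zeros in the open half-plane containing $\zeta$.

## 2. The kernel at a nonreal point

Let $\sigma$ be any positive measure with finite moments and infinite support, and let $K=K_n$ be its kernel. Fix $z=a+iy$ with $y>0$, and put
$$\beta(\zeta)=\frac{\zeta-z}{\zeta-\bar z},\qquad k(\zeta)=\frac{K(\zeta,z)}{\sqrt{K(z,z)}},\qquad k^*(\zeta)=\overline{k(\bar\zeta)}.$$
Then $\|k\|=1$, and $\deg k=n-1$ because $p_{n-1}(z)\ne0$. On $\mathbb R$ put
$$b=\beta k^*/k,\qquad v=\omega_z/|k|^2,$$
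so that $|b|=1$.

Parts (i)–(iii) of the next lemma are forms of classical facts: the Christoffel–Darboux formula, the Bernstein–Szegő approximation and the Weyl disc estimate (cf. [dB]). Approximations adapted to a point are used on the unit circle in [BN].

**Lemma 4.**

(i) *The polynomial $k$ has no zeros in the closed upper half-plane. For $\operatorname{Im}\zeta>0$,*
$$(1-|\beta(\zeta)|^2)K(\zeta,\zeta)\le|k(\zeta)|^2\le K(\zeta,\zeta).$$

(ii) *For real $s,t$,*
$$\tfrac12|\beta(s)-\beta(t)|^2K(s,t)^2=\big(1-\operatorname{Re}\,b(s)\overline{b(t)}\big)|k(s)|^2|k(t)|^2.$$

(iii) *For $|c|\le1$ let $d\sigma^c=(1+\operatorname{Re}(cb))\,v\,dt$. For $\operatorname{Im}\zeta>0$,*
$$\Big|\int\frac{d(\sigma^c-\sigma)(t)}{t-\zeta}\Big|\le\frac2{\operatorname{Im}\zeta\;K(\zeta,\zeta)}.$$

(iv) $\displaystyle\Big|\int\omega_z(t)K(t,t)\,d\sigma(t)-\frac1{2\pi}\,\partial_y\log\big(yK(z,z)\big)\Big|\le\frac1{2\pi y}.$

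*Proof.* Multiplication by $\beta$ maps $\{P\in\mathcal P_n:P(\bar z)=0\}=(k^*)^\perp$ isometrically onto $\{P\in\mathcal P_n:P(z)=0\}=k^\perp$. Comparing the reproducing kernels of these subspaces gives
$$\big(1-\beta(\zeta)\overline{\beta(\xi)}\big)K(\zeta,\xi)=k(\zeta)\overline{k(\xi)}-\beta(\zeta)\overline{\beta(\xi)}\,k^*(\zeta)\overline{k^*(\xi)}.\tag{3}$$
Taking $\xi=\zeta$ gives the lower bound in (i), which excludes zeros in the open half-plane. The upper bound follows from (2). If $k(t)=0$ for a real $t$, then $k^*(t)=0$, and (3) gives $K(\cdot,t)\equiv0$. This contradicts $K(t,t)>0$. Part (ii) follows by taking squared moduli in (3).

For (iii), let $\operatorname{Im}\xi>0$ and $P\in\mathcal P_n$. By (3), for real $t$,
$$P(t)\overline{K(t,\xi)}\,v(t)=\frac{\omega_z(t)}{1-\overline{\beta(t)}\beta(\xi)}\left(k(\xi)\frac{P(t)}{k(t)}-\beta(\xi)k^*(\xi)\frac{\overline{\beta(t)}P(t)}{\overline{k(t)}}\right).$$
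The map $\beta$ sends $\omega_z\,dt$ to normalized arc length on the unit circle, and $P/k$ is bounded and analytic in the upper half-plane. By Cauchy's formula, the first term integrates to $P(\xi)$. The second term is $\omega_z$ times the conjugate of a bounded analytic function vanishing at $z$, so it integrates to $0$.

The functions $K(\cdot,\xi)$ span $\mathcal P_n$. Hence $v\,dt$ and $\sigma$ induce the same inner product on $\mathcal P_n$. Moreover, if $\deg Q\le2n-2$, then
$$\int Qbv\,dt=\int Q\beta k^{-2}\omega_z\,dt=0,$$
again because $\beta(z)=0$. So the positive measure $\sigma^c$ has the same moments as $\sigma$ up to order $2n-2$.

Now take $P=K(\cdot,\zeta)/K(\zeta,\zeta)$. The polynomial $(1-P(t)^2)/(t-\zeta)$ has the same integral against both measures. Therefore
$$\Big|\int\frac{d(\sigma^c-\sigma)}{t-\zeta}\Big|=\Big|\int\frac{P^2\,d(\sigma^c-\sigma)}{t-\zeta}\Big|\le\frac{2\|P\|^2}{\operatorname{Im}\zeta},$$
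which is (iii).

For (iv), let $T$ be the compression to $\mathcal P_n$ of multiplication by $(t-z)^{-1}$. Define operators on $\mathcal P_n$ by
$$D_0P=\frac{P-P(z)}{t-z},\qquad DP=D_0P-\frac{P(z)}{k(z)}D_0k.$$
Since $D_0$ is nilpotent, $\operatorname{Tr}D=-k'(z)/k(z)$. Also $T=D$ on $k^\perp$, and $Dk=0$. Thus
$$\int\frac{K(t,t)\,d\sigma}{t-z}=\operatorname{Tr}T=-\frac{k'(z)}{k(z)}+\int\frac{|k|^2d\sigma}{t-z}.$$
Take imaginary parts. We have $-\operatorname{Im}(k'(z)/k(z))=\frac12\partial_y\log K(z,z)$, and the imaginary part of the last integral lies in $[0,1/y]$. This gives (iv). ∎

## 3. Proof of Theorem 2

An affine image of an orthogonal polynomial ensemble is again such an ensemble, so we may assume $x=0$ and $\ell=1$. Take $z=i$ in Lemma 4. Then
$$|\beta(s)-\beta(t)|=\frac{2|s-t|}{\sqrt{1+s^2}\sqrt{1+t^2}}.$$
So $f$ extends continuously to $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$, and
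$$q(s,t):=\frac{(f(s)-f(t))^2}{|\beta(s)-\beta(t)|^2}\le\frac{|f|_*^2}4,$$
where we set $q=0$ on the diagonal.

In the ensemble of any measure $\sigma$, the variance of $X=\sum f(\lambda_j)$ is $\frac12\iint(f(s)-f(t))^2K(s,t)^2d\sigma\,d\sigma$. By Lemma 4(ii),
$$\operatorname{Var}_\sigma X=\iint q(s,t)\big(1-\operatorname{Re}\,b(s)\overline{b(t)}\big)|k(s)|^2|k(t)|^2\,d\sigma(s)\,d\sigma(t).\tag{4}$$
Here $q$ is integrated against a positive measure of mass $1-|\int b|k|^2d\sigma|^2\le1$. Hence $\operatorname{Var}_\sigma X\le|f|_*^2/4$ for every $\sigma$.

We now use exponential tilting, as in Pastur [P]. Tilting the ensemble of $\mu$ by $e^{sX}$ gives the ensemble of $e^{sf}\mu$. So $\Lambda(s)=\log\mathbb E e^{s(X-\mathbb EX)}$ satisfies
$$\Lambda(0)=\Lambda'(0)=0,\qquad\Lambda''(s)=\operatorname{Var}_{e^{sf}\mu}X.\tag{5}$$
The variance bound is uniform in the measure, so $\Lambda(s)\le s^2|f|_*^2/8$. Chernoff's inequality gives the tail bound. ∎

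## 4. Good points

In Sections 4–6, $\mu$ has compact support and $w$ is not zero almost everywhere. We take $w=0$ off the support.

**Definition.** A positive Lebesgue point $x$ is *good* if there are measurable functions $\varphi,\psi\ge0$ and a constant $C$ such that
$$\int_{\mathbb R}|P|^2e^{-2n\varphi-2\psi}\,dt\le C\|P\|^2\qquad(n\ge1,\ P\in\mathcal P_n),\tag{G1}$$
$$\int_{\mathbb R}\frac{\varphi(t)}{(t-x)^2}\,dt<\infty,\qquad\sup_{r>0}\frac1r\int_{x-r}^{x+r}\psi\,dt<\infty.\tag{G2}$$
The set $G$ in Theorem 1 is the set of good points.

The next proposition replaces the Szegő condition. Its main step is a weighted variant of the harmonic-measure proof of the Logvinenko–Sereda theorem (see [HJ]).

**Proposition 5.** *Almost every point of $\{w>0\}$ is good. So is every positive Lebesgue point satisfying (1).*

*Proof.* **Step 1: a crude bound.** Put $S_m=\{w\ge1/m\}$, and choose $m$ such that $S=S_m$ has Lebesgue measure $|S|>0$. For every real $a$, rearrangement gives $|S|^{-1}\int_S\log|t-a|\,dt\ge\log(|S|/2e)$. If $\gamma_j$ is the leading coefficient of $p_j$, Jensen's inequality gives
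$$1\ge\frac1m\int_Sp_j^2\,dt\ge\frac{|S|}m\gamma_j^2\Big(\frac{|S|}{2e}\Big)^{2j}.$$
So $\gamma_j$ grows at most exponentially. The zeros of all the $p_j$ lie in a fixed bounded interval. By (2), there is therefore a constant $B>0$ with
$$|P(t)|\le(2+|t|)^{Bn}\|P\|\qquad(t\in\mathbb R,\ P\in\mathcal P_n).\tag{6}$$

If (1) holds, take a small interval $J$ centred at $x$ and set
$$\psi=\tfrac12\,1_J\log^+(1/w),\qquad\varphi=(B+1)\,1_{\mathbb R\setminus J}\log(2+|t|).$$
Then (G1) and (G2) hold. This proves the second assertion.

**Step 2: the weight.** Define
$$F_m=\{t:\ |S_m\cap[t-r,t+r]|\ge r\text{ for all }0<r\le1/m\}.$$
These sets are compact. By the Lebesgue density theorem, $|F_m\setminus S_m|=0$, and $\bigcup_mF_m$ contains almost all of $\{w>0\}$. Fix $m$ with $|F_m|>0$, and write $F=F_m$ and $S=S_m$. It suffices to show that almost every point of $F$ is good.

Let $\nu_F$ be the equilibrium measure of $F$, and let
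$$g(\zeta)=\int\log|\zeta-t|\,d\nu_F(t)-\log\operatorname{cap}F$$
be the Green function. It is nonnegative everywhere, and positive and harmonic on $\mathbb C\setminus F$. It vanishes quasi-everywhere on $F$, hence almost everywhere on $F$. By Fubini's theorem, $g(\zeta)=\int g\,\omega_\zeta\,dt$ for nonreal $\zeta$.

Since $g(t)\sim\log|t|$ at infinity, we can choose $A\ge1$ such that
$$Ag(t)\ge(B+1)\log(2+|t|)\quad\text{for all real $t$ with }\operatorname{dist}(t,F)\ge1/m.\tag{7}$$
We take $\varphi=Ag$ and $\psi=0$.

**Step 3: proof of (G2).** For almost every $x\in F$ we have $g(x)=0$ and $M\nu_F(x)<\infty$. For such $x$,
$$\frac y\pi\int\frac{g(t)\,dt}{(t-x)^2+y^2}=g(x+iy)-g(x)=\frac12\int\log\Big(1+\frac{y^2}{(t-x)^2}\Big)d\nu_F(t)\le\pi y\,M\nu_F(x).$$
The last step uses that the kernel $\frac12\log(1+y^2/s^2)$ is even, decreasing in $|s|$, and has integral $\pi y$. Divide by $y$ and let $y\downarrow0$. Monotone convergence gives (G2).

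**Step 4: proof of (G1).** Let $0\ne P\in\mathcal P_n$ and $H=|P|e^{-nAg}$. The function $H$ is bounded and is $O(1/|\zeta|)$ at infinity, so $H\in L^2(dt)$. Its logarithm is subharmonic on $\mathbb C\setminus F$, and
$$\log H(\zeta)\le\int\omega_\zeta\log H\,ds\qquad(\zeta\notin\mathbb R).\tag{8}$$

Let $t$ be real with $0<d=\operatorname{dist}(t,F)\le1/m$. Let $\kappa_t$ be the average of $\omega_\zeta$ over the disc $|\zeta-t|<d/2$ with respect to area. It is a probability density on $\mathbb R$, and with absolute constants,
$$\kappa_t(s)\le\frac{Cd}{d^2+(s-t)^2}\quad(s\in\mathbb R),\qquad\kappa_t(s)\ge\frac cd\quad(|s-t|\le2d).$$
For the upper bound when $|s-t|\le d$, integrate $\omega_\zeta(s)\le1/(\pi|s-\zeta|)$ over the disc. The other cases follow directly from the formula for $\omega_\zeta$.

Applying the definition of $F$ at a point of $F$ nearest to $t$ gives $|S\cap[t-2d,t+2d]|\ge d$. Hence $\int_S\kappa_t\ge\theta$ for an absolute constant $\theta>0$.

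The sub-mean value inequality and (8) give $\log H(t)\le\int\kappa_t\log H$. For any $L\ge1$, Jensen's inequality now yields
$$L^\theta H(t)\le\exp\int\kappa_t\log\big(L^{1_S}H\big)\le\int\kappa_t\,L^{1_S}H\le CL\,M(1_SH)(t)+C\,MH(t).$$

It remains to treat the other real points. Almost everywhere on $F$ we have $H=1_SH$. Where $\operatorname{dist}(t,F)>1/m$, (6) and (7) give $H(t)\le\|P\|/(2+|t|)$. Combining the three regions with the maximal theorem,
$$\|H\|_{L^2(dt)}\le(1+CL^{1-\theta})\|1_SH\|_{L^2(dt)}+CL^{-\theta}\|H\|_{L^2(dt)}+\|P\|.$$
Choose $L$ with $CL^{-\theta}\le\frac12$ and absorb the middle term. Since $\int_SH^2dt\le\int_S|P|^2dt\le m\|P\|^2$, we obtain (G1). ∎

## 5. Comparing scales

Fix a positive Lebesgue point $x$. From now on constants may depend on $\mu$ and $x$. Let
$$\Gamma=\{a+iy:\ 0<y\le1,\ |a-x|\le y\}.$$
For points $z,z'$ we write $y,y'$ for their imaginary parts. For $z\in\Gamma$ and real $t$,
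$$\tfrac13|t-z|^2\le(t-x)^2+y^2\le3|t-z|^2.\tag{9}$$
Since $M\mu(x)<\infty$, it follows that
$$\int\omega_z\,d\mu\le C\qquad(z\in\Gamma).\tag{10}$$
If $x$ is good, then (G2) and (9) also give
$$\int\psi\,\omega_z\,dt\le C,\qquad\int\varphi\,\omega_z\,dt\le Cy\qquad(z\in\Gamma).\tag{11}$$

We first record a standard lower bound.

**Lemma 6.** *If $z=a+iy\in\Gamma$ and $y\ge1/n$, then $K_n(z,z)\ge K_n(a,a)\ge c/y$. In particular, $K_n(x,x)\ge cn$.*

*Proof.* Let $m$ be the odd member of $\{n-1,n\}$. Fix $D$ with $|t-a|\le D$ whenever $t\in\operatorname{supp}\mu$ and $|a-x|\le1$. Put $Q(t)=T_m(s)/(ms)$, where $s=(t-a)/D$ and $T_m$ is the Chebyshev polynomial. Then $Q\in\mathcal P_n$ and $|Q(a)|=1$.

Since $|T_m(\sin\vartheta)|=|\sin m\vartheta|$, on the support of $\mu$ we have
$$Q(t)^2\le\min\big(1,\,2Dy/|t-a|\big)^2\le Cy\,\omega_z(t).$$
Now apply (10) and (2). ∎

Define
$$L_n(z)=\frac{\log\big(yK_n(z,z)\big)}{2\pi ny}.$$
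The next estimate says that $L_n$ is nearly constant over all mesoscopic scales, uniformly in $n$.

**Proposition 7.** *Let $x$ be good. There is a nondecreasing function $\eta$ with $\eta(0+)=0$ such that, for all $n$ and all $z,z'\in\Gamma$ with $1/n\le y\le y'$,*
$$|L_n(z)|\le C,\qquad|L_n(z)-L_n(z')|\le\eta(y')+\frac C{ny}.$$

*Proof.* Apply Lemma 4 to $\mu$ at the point $z$, and put
$$R(\zeta)=\sqrt{\pi/y}\,(\zeta-\bar z)\,k(\zeta).$$
This polynomial has no zeros in the closed upper half-plane. On $\mathbb R$ it satisfies $|R|^2\omega_z=|k|^2$ and $|R|^{-2}=v$.

We have $1-|\beta(z')|^2=4yy'/|z'-\bar z|^2$ and $|z'-\bar z|^2\le8y'^2$. Lemma 4(i) therefore gives
$$4\pi\le\frac{|R(z')|^2}{y'K_n(z',z')}\le8\pi\frac{y'}y.$$
Hence
$$\pi ny'L_n(z')=\int\omega_{z'}\log|R|\,dt+O(y'/y).\tag{12}$$

On $\mathbb R$ write $\log|R|=u+r$, where $u=\min(\log^+|R|,\,n\varphi)$. Then $0\le u\le n\varphi$. Since $\log^+s\le s^2$,
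$$|r|\le|R|^{-2}+|R|^2e^{-2n\varphi-2\psi}+\psi.$$
Each of the three terms has a bounded integral against $\omega_z$.

- For the first, Lemma 4(iii) with $c=0$, together with (10) and Lemma 6, gives
$$\int v\,\omega_z\,dt\le\int\omega_z\,d\mu+\frac2{\pi yK_n(z,z)}\le C.$$
- For the second, the integral equals $\int|k|^2e^{-2n\varphi-2\psi}dt$, which is bounded by (G1).
- For the third, use (11).

By (9), $\omega_{z'}\le9(y'/y)\,\omega_z$. Hence $\int|r|\,\omega_{z'}\,dt\le Cy'/y$, and (12) becomes
$$L_n(z')=\frac1{\pi^2}\int\frac{u(t)/n}{|t-z'|^2}\,dt+O\Big(\frac1{ny}\Big).\tag{13}$$
The function $u$ does not depend on $z'$, and (13) holds in particular for $z'=z$. Since $0\le u/n\le\varphi$, both claims follow, with
$$\eta(Y)=\frac2{\pi^2}\sup_{\zeta\in\Gamma,\ \operatorname{Im}\zeta\le Y}\int\varphi(t)\,\Big|\frac1{|t-\zeta|^2}-\frac1{(t-x)^2}\Big|\,dt.$$
By (9), the integrand is at most $4\varphi(t)/(t-x)^2$. So $\eta(0+)=0$ by (G2) and dominated convergence. ∎

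We now relate $L_n$ to the mean density. Put
$$V_n(z)=\int\omega_z\,d\nu_n,\qquad A_n(Y)=\frac1Y\int_Y^{2Y}V_n(x+iy)\,dy.$$
Lemma 4(iv) says that $|V_n-\partial_y(yL_n)|\le1/(2\pi ny)$. Integrating, for $0<s<s'$,
$$\int_s^{s'}V_n(a+iy)\,dy=s'L_n(a+is')-sL_n(a+is)+O\Big(\frac{\log(s'/s)}n\Big).\tag{14}$$
In particular, $A_n(Y)=2L_n(x+2iY)-L_n(x+iY)+O(1/(nY))$. If $x$ is good, Proposition 7 gives
$$A_n(Y)\le C,\qquad|A_n(Y)-L_n(z)|\le3\eta(2Y)+\frac C{ny}\tag{15}$$
whenever $z\in\Gamma$ and $1/n\le y\le Y\le\frac12$.

## 6. Proof of Theorem 1

Proposition 5 gives the claims about the size of $G$. Fix $x\in G$.

### Part (a)

The lower bound is Lemma 6. By (2) and Proposition 7,
$$K_n(x,x)\le K_n(x+i/n,\,x+i/n)=n\,e^{2\pi L_n(x+i/n)}\le Cn.$$

### Part (b)

Let $W=[x-\ell,x+\ell]$ and $N=n\ell\ge1$. Since $x$ is a positive Lebesgue point, we can choose $\ell_0\le\frac12$ so that, for $\ell\le\ell_0$, the set
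$$Z=\{t\in(x+\ell,x+2\ell):\ w(t)\ge w(x)/2\}$$
has measure at least $\ell/2$.

Let $P\in\mathcal P_n$ with $\|P\|=1$, and put $\delta=\int_{\mathbb R\setminus W}|P|^2d\mu\in(0,1]$. We claim that $\delta\ge e^{-C_1N}$ for a constant $C_1\ge1$.

Reflecting zeros across $\mathbb R$ does not change $|P|$ on $\mathbb R$. So we may assume that $P$ has no zeros in the open upper half-plane. Put $H=|P|e^{-n\varphi-\psi}$. By (G1) and the definition of $Z$,
$$\int H^2\,\delta^{-1_Z}\,dt\le C.$$
For $s\in W$ let $z=s+i\ell\in\Gamma$. Then $|P(s)|\le|P(z)|$, $\omega_z\le1/(\pi\ell)$, and $\int_Z\omega_z\ge\theta_0:=1/(20\pi)$. Jensen's inequality gives $\int\omega_z\log(H^2\delta^{-1_Z})\,dt\le\log(C/\ell)$. Together with (11), this yields
$$\log|P(s)|^2\le\int\omega_z\log|P|^2\,dt\le\log(C/\ell)+\theta_0\log\delta+CN.$$
Since $\mu(W)\le C\ell$, integrating $|P|^2$ over $W$ gives $1-\delta\le Ce^{CN}\delta^{\theta_0}$. The claim follows by considering separately $\delta\ge\frac12$ and $\delta<\frac12$.

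Let $\chi_1,\dots,\chi_n$ be the eigenvalues of the compression of $1_W$ to $\mathcal P_n$. By the claim, $0\le\chi_j\le1-e^{-C_1N}$. Concavity of the logarithm then gives $\log(1-\chi_j)\ge-2C_1N\chi_j$.

For $\ell\le y\le2\ell$ we have $\omega_{x+iy}\ge1/(5\pi\ell)$ on $W$. So by (15),
$$\sum_j\chi_j=n\nu_n(W)\le5\pi NA_n(\ell)\le CN.$$
The probability that $W$ contains no point is $\prod_j(1-\chi_j)$, which is therefore at least $e^{-CN^2}$.

### Convergence of the mean density

Now suppose that $\nu_n\to\nu$. For fixed $Y$, the numbers $A_n(Y)$ converge to a limit $A(Y)$ determined by $\nu$ and $x$.

Let $Y'\le Y\le\frac12$. Apply (15) with $z=x+iY'$ to both $Y$ and $Y'$, and let $n\to\infty$. This gives $|A(Y)-A(Y')|\le6\eta(2Y)$. Hence
$$\rho:=\lim_{Y\downarrow0}A(Y)\in[0,\infty)$$
exists. In (15), let $n\to\infty$ and then $Y\downarrow0$. For any $z_n\in\Gamma$ with $y_n\to0$ and $ny_n\ge1$, we obtain
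$$|L_n(z_n)-\rho|\le\frac C{ny_n}+o(1).\tag{16}$$

Let $\ell_n\to0$ and $n\ell_n\to\infty$. Define
$$\tilde\nu_n(E)=\frac{\nu_n(x+\ell_nE)}{\ell_n},\qquad U_n(\zeta)=\int\omega_\zeta\,d\tilde\nu_n=V_n(x+\ell_n\zeta).$$
By (14) and (16),
$$\int_s^{s'}U_n(a+iy)\,dy\to\rho\,(s'-s)\qquad(|a|<s<s').\tag{17}$$
Harnack's inequality shows that $U_n(i)$ is bounded. So the measures $\omega_i\tilde\nu_n$ have bounded mass on the compact space $\hat{\mathbb R}$.

Consider a subsequence along which they converge weakly, to $\gamma$ say. Then $U_n$ converges locally uniformly in the upper half-plane to the harmonic function $\int(\omega_\zeta/\omega_i)\,d\gamma$. By (17), this function equals $\rho$ in the cone $|\operatorname{Re}\zeta|<\operatorname{Im}\zeta$, and hence in the whole half-plane. Uniqueness in the Herglotz representation gives $d\gamma=\rho\,\omega_i\,dt$. Therefore
$$\frac{\mathbb EX_n(f;x,\ell_n)}{n\ell_n}=\int f\,d\tilde\nu_n\to\rho\int f\,dt\qquad(f\in C_c(\mathbb R)).\tag{18}$$

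To identify $\rho$, let $f\in C_c(\mathbb R)$ and $r_j\downarrow0$. Choose increasing indices $n_j$ such that $n_jr_j\ge j$ and
$$\frac1{r_j}\Big|\int f\Big(\frac{t-x}{r_j}\Big)d(\nu_{n_j}-\nu)(t)\Big|\le\frac1j.$$
Applying (18) along $n_j$ with $\ell_{n_j}=r_j$ shows that
$$\frac1r\int f\Big(\frac{t-x}r\Big)d\nu(t)\to\rho\int f\,dt\qquad(r\downarrow0).\tag{19}$$
By approximation from above and below, (18) and (19) extend to compactly supported Riemann integrable $f$. Taking $f=1_{[-1,1]}$ in (19) shows that $\rho(x)$ exists and equals $\rho$.

### Part (c)

Let $\tau_n=w(x)K_n(x,x)$. By (a), $\tau_n/n$ stays in a compact subset of $(0,\infty)$. Pass to any subsequence along which $\tau_n/n\to\tau$.

For $s>\tau$, put $z_n=x+is/\tau_n$. Then $ny_n\to s/\tau>1$, and Theorem ELS gives
$$y_nK_n(z_n,z_n)\to\frac{\sinh2\pi s}{2\pi w(x)}.$$
By (16),
$$\Big|\frac\tau{2\pi s}\log\frac{\sinh2\pi s}{2\pi w(x)}-\rho\Big|\le\frac{C\tau}s,$$
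with $C$ independent of $s$. Letting $s\to\infty$ gives $\tau=\rho$. Thus $\rho>0$ and $\tau_n/n\to\rho$.

### Part (d)

Choose nonzero compactly supported Lipschitz functions $f_-\le f\le f_+$ with $\rho\int(f_+-f_-)<\varepsilon/3$. Write $N=n\ell_n$ and $X_\pm=X_n(f_\pm;x,\ell_n)$. By (18), for large $n$,
$$\Big|\frac{\mathbb EX_\pm}N-\rho\int f\Big|\le\frac\varepsilon2.$$
On the event in (d), we therefore have $X_+-\mathbb EX_+\ge\varepsilon N/2$ or $X_--\mathbb EX_-\le-\varepsilon N/2$. Theorem 2 gives (d) with $c=\varepsilon^2/(2\max_\pm|f_\pm|_*^2)$. ∎

**Remark.** The proof of (d) uses only Theorem 2 and the convergence of means (18). It therefore applies to any $n$-dependent measures satisfying (18). In the local law for varying measures in [BD1, §5], the sine-kernel hypothesis can thus be dropped, and the speed $n^{1-\alpha}$ improves to $n^{2(1-\alpha)}$.

## 7. Proof of Theorem 3

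The assertion about compactly supported measures follows from Lemma 6.

Fix $u\in\mathbb R$ and put $h=e^{uf}$, a positive continuous function on $\hat{\mathbb R}$. Define
$$\tilde\mu_n(E)=\frac{\mu(x+\ell_nE)}{\ell_nw(x)},\qquad\sigma_n=h\,\tilde\mu_n.$$
We will prove that
$$\operatorname{Var}_{\sigma_n}\Big(\sum_jf(\lambda_j)\Big)\to\Sigma_f^2.\tag{20}$$
These variances are bounded by $|f|_*^2/4$, uniformly in $n$ and $u$. So (5), (20) and dominated convergence show that the centred Laplace transform of $X_n(f;x,\ell_n)$ tends to $e^{s^2\Sigma_f^2/2}$ for every real $s$. This implies the theorem.

Write $\omega=\omega_i$. The measure $|\mu-w(x)dt|$ has zero derivative at $x$, so its Poisson integral at $x+i\ell_n$ tends to $0$. After rescaling, this gives
$$\int\omega\,d|\sigma_n-h\,dt|\to0.\tag{21}$$
By (2), for every $r>0$ the kernel of $\sigma_n$ satisfies
$$K_n^{\sigma_n}(ir,ir)\ge K_n^{\sigma_n}(0,0)\ge\frac{w(x)\,\ell_nK_n(x,x)}{\max h}\to\infty.\tag{22}$$
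Let $k_n,b_n,v_n,\sigma_n^c$ be the objects of Lemma 4 for $\sigma_n$ and $z=i$.

**Step 1: weak convergence.** Fix $|c|\le1$. By Lemma 4(iii) and (22),
$$\int\phi\,\omega\,d(\sigma_n^c-\sigma_n)\to0$$
for $\phi=1$, because $\pi\omega=\operatorname{Im}(t-i)^{-1}$. The same holds for $\phi=(t+i)/(t-ir)$ with $r>1$, because then
$$\phi\,\omega=\frac1{\pi i(r-1)}\Big(\frac1{t-ir}-\frac1{t-i}\Big).$$
It also holds for the conjugates of these functions.

Their span contains $1$ and $(t\pm ir)^{-1}$ for all $r>1$, and so it is dense in $C(\hat{\mathbb R})$. Indeed, an annihilating measure has Cauchy transform zero in both half-planes. It is thus concentrated at $\infty$, and it has total mass zero.

The positive measures $\omega\sigma_n^c$ have bounded mass. With (21), we conclude that
$$\big(1+\operatorname{Re}(cb_n)\big)v_n\,\omega\,dt\to h\,\omega\,dt\quad\text{weakly on }\hat{\mathbb R}.\tag{23}$$

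**Step 2: strong convergence.** This step is a local form of an argument used to prove Rakhmanov's theorem (cf. [MNT1]). Let $h_n$ be the density of the absolutely continuous part of $\sigma_n$. Put
$$\alpha_n=\sqrt{h_n/v_n},\qquad\alpha_n'=\sqrt{v_n/h}.$$
We have three facts:

- $\int\alpha_n^2\,\omega\,dt=\int|k_n|^2h_n\,dt\le1$, since $\|k_n\|=1$;
- $\int\alpha_n'^2\,\omega\,dt\to1$, by (23) with $c=0$;
- $\alpha_n\alpha_n'=\sqrt{h_n/h}\to1$ in $L^1(\omega\,dt)$, by (21).

Hence $\int(\alpha_n-\alpha_n')^2\omega\,dt\to0$. Since $(\alpha_n+\alpha_n')^2=(\alpha_n-\alpha_n')^2+4\alpha_n\alpha_n'$, both $\alpha_n$ and $\alpha_n'$ tend to $1$ in measure with respect to $\omega\,dt$. By Scheffé's lemma, their squares tend to $1$ in $L^1(\omega\,dt)$. As $|k_n|^2\sigma_n$ is a probability measure, this gives
$$|k_n|^2\sigma_n\to\omega\,dt\ \text{ in total variation},\qquad v_n\to h\ \text{ in }L^1(\omega\,dt).\tag{24}$$

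**Step 3: the oscillating term.** Subtract (23) with $c=0$ from (23) with $c=1$ and with $c=-i$. This gives $\int\phi\,b_nv_n\,\omega\,dt\to0$ for all $\phi\in C(\hat{\mathbb R})$. By (24) and $|b_n|=1$, we may replace $v_n$ by $h$. Hence $b_n\to0$ weakly in $L^2(\omega\,dt)$. Testing against products of functions of one variable shows that $b_n(s)\overline{b_n(t)}\to0$ weakly in $L^2(\omega(s)\omega(t)\,ds\,dt)$.

The function $q$ in (4) is bounded and does not depend on $n$. By (24) and the weak convergence just proved, the right side of (4) for $\sigma_n$ tends to
$$\iint q(s,t)\,\omega(s)\,\omega(t)\,ds\,dt=\frac1{4\pi^2}\iint\Big(\frac{f(s)-f(t)}{s-t}\Big)^2ds\,dt.$$
This is (20). ∎
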